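# Rigid varieties with prescribed field of moduli, fields of definition and automorphism group

Claude

*Autonomous unpublished manuscript*

**Abstract.** A rigid variety with ample canonical bundle is defined over a number field. Its field of moduli, fields of definition and automorphism group are encoded in a finite gerbe. We prove that every finite gerbe over every number field occurs, in every dimension at least two. In dimensions two and three the examples are compact ball quotients in a single commensurability class. In particular, every finite group is the automorphism group of a compact complex hyperbolic 3-manifold. We also prove that every number field is the field of moduli of a Hurwitz curve.

## 1. Introduction

Number fields are subfields of $\overline{\mathbb Q}\subset\mathbb C$, and $\mathcal G_K=\mathrm{Gal}(\overline{\mathbb Q}/K)$. A *ball quotient* is a smooth projective variety over $\overline{\mathbb Q}$ whose complex points form a manifold $B\backslash\mathbb B^n$, with $B<\mathrm{PU}(n,1)$ a torsion-free cocompact lattice. We call $Y$ *rigid* if $H^1(Y,T_Y)=0$. Ball quotients of dimension at least two are rigid [CV].

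### The problem

Bauer, Catanese and Pignatelli [BCP, §4] ask what the fields of definition of rigid varieties are, and what the Galois orbits of the corresponding isolated points of moduli space are. We determine exactly which possibilities occur for varieties with ample canonical bundle.

Let $Y$ be a smooth connected projective variety over $\overline{\mathbb Q}$ with ample canonical bundle. Let $\mathcal A(Y)$ be the group of all automorphisms of the field $\overline{\mathbb Q}(Y)$, with the topology of pointwise convergence. Birational maps between such varieties are isomorphisms, so $\mathcal A(Y)$ is the group of semilinear automorphisms of $Y$. It is profinite, and there is an exact sequence
$$1\to \mathrm{Aut}(Y)\to\mathcal A(Y)\to\mathcal G_K\to1,$$
where $K$ is the *field of moduli* of $Y$. The Galois orbit of the isomorphism class of $Y$ is $\mathcal G_{\mathbb Q}/\mathcal G_K$. By Weil descent, $Y$ has a model over a number field $L$ if and only if $L\supset K$ and the sequence splits continuously over $\mathcal G_L$.

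A *finite gerbe over $K$* will mean a surjection of profinite groups $E\to\mathcal G_K$ with finite kernel. The sequence above is the residual gerbe of $Y$ in its moduli stack. The problem is to decide which finite gerbes come from rigid varieties.

### Previous results

*Without rigidity.* Bragg and Lieblich [BrL] realize every finite gerbe by curves, and by canonically polarized varieties constructed from curves. Their theorem does not address rigidity.

*Galois actions.* Easton–Vakil [EV] and Bauer–Catanese–Grunewald [BCG] proved that $\mathcal G_{\mathbb Q}$ acts faithfully on the irreducible, respectively connected, components of the moduli space of surfaces of general type. González-Diez and Jaikin-Zapirain [GJ] proved faithfulness on Beauville surfaces, which are rigid. They also proved it for regular dessins of any fixed hyperbolic type, which includes Hurwitz curves [Ku]. Faithfulness says that the fields of moduli together generate $\overline{\mathbb Q}$. It does not say which fields occur.

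*Regular dessins.* Conder, Jones, Streit and Wolfart [CJSW] noted that the known fields of moduli of regular dessins were all abelian. Later constructions realized $\mathbb Q(\sqrt[3]2)$ [HC] and fields $\mathbb Q(\zeta_p,\sqrt[p]q)$ [DKU].

*Automorphism groups.* Every finite group is the isometry group of a compact real hyperbolic manifold in each dimension at least two [BL], which can be taken arithmetic [BCW]. Lubotzky and Stover [LS] proved that every finite group is the automorphism group of a ball quotient of dimension two. In higher dimensions their result is conditional on the existence of a cocompact nonarithmetic lattice with a Fuchsian quotient.

### Results

**Theorem A.** *For $n=2$ and $n=3$ there is a cocompact lattice $\Gamma_n<\mathrm{PU}(n,1)$ with the following property. For every number field $K$ and every finite gerbe $E\to\mathcal G_K$, there are infinitely many non-isomorphic ball quotients $Y$, uniformized by finite-index subgroups of $\Gamma_n$, such that $\mathcal A(Y)\cong E$ as profinite groups over $\mathcal G_{\mathbb Q}$.*

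*Consequently, for every $d\ge2$, every finite gerbe over a number field is realized by infinitely many rigid $d$-folds with ample canonical bundle.*

**Corollary B.** *Let $n\in\{2,3\}$. The following hold for ball quotients $Y$ uniformized by subgroups of $\Gamma_n$.*

1. *Every number field is the field of moduli, and the smallest field of definition, of some $Y$. Thus every finite transitive continuous $\mathcal G_{\mathbb Q}$-set occurs as a Galois orbit.*
2. *For every $\alpha\in\mathrm{Br}(K)$ there is a $Y$ that has a model over a number field $L$ exactly when $L\supset K$ and $L$ splits $\alpha$.*
3. *Every finite group is both the automorphism group and the full isometry group of infinitely many $Y$.*
4. *If $\sigma\in\mathcal G_{\mathbb Q}$ is neither the identity nor complex conjugation, then $\pi_1(Y^\sigma(\mathbb C))\not\cong\pi_1(Y(\mathbb C))$ for some $Y$.*

Part 3 answers the question of [BL, §6.5] in complex dimension three.

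**Theorem C.** *Let $a,b,c$ be positive integers with $1/a+1/b+1/c<1$. Every number field is the field of moduli of infinitely many regular dessins of type $(a,b,c)$. In particular, every number field is the field of moduli of infinitely many Hurwitz curves.*

### Method

We follow the strategy of Lubotzky and Stover, which builds on [BL]. One pulls covers back along a fibration over a curve, removes unwanted symmetries using distinct primes and a counting argument, and removes torsion by passing to the graph of a homomorphism.

We carry this out in the arithmetic fundamental group, where Galois automorphisms are among the symmetries to be removed or prescribed. As in [GJ], the arithmetic input is a theorem of Hoshi and Mochizuki. Section 2 gives the new group-theoretic step, which realizes an arbitrary gerbe as a normalizer quotient. Section 4 replaces the commensurator used in [LS] by the stabilizer of a foliation, so that nonarithmeticity is no longer needed.

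## 2. Normalizers in extensions of Fuchsian groups

In this section $T<\mathrm{PSL}_2(\mathbb R)$ is a cocompact Fuchsian group acting on the disc $\mathbb D$, and $\Delta=\widehat T$ is a closed normal subgroup of a profinite group $P$. Homomorphisms and actions of profinite groups are continuous. We assume:

$$\text{the centralizer of }\Delta\text{ in }P\text{ is trivial.}\tag{H}$$

For $V$ open in $\Delta$, let $g(V)$ be the genus of $(V\cap T)\backslash\mathbb D$. Call $V$ a *surface subgroup* if $V\cap T$ is torsion-free; then $g(V)\geq2$. The surface subgroups that are normal in $P$ form a neighbourhood basis of $1$ in $\Delta$.

The automorphism group of a compact Riemann surface of genus at least two acts faithfully on its first cohomology modulo $3$ (Serre's lemma). Hence:

$$\text{if }V\lhd\Delta\text{ is a surface subgroup, then }\Delta/V\text{ acts faithfully on }H^1(V,\mathbb F_3).\tag{S}$$

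**Lemma 2.1.** *An element $x\in P$ that normalizes every surface subgroup is trivial.*

*Proof.* Let $V\lhd\Delta$ be a surface subgroup. The element $x$ normalizes $V$ and the kernel of every homomorphism $V\to\mathbb F_3$. It therefore preserves every line in $H^1(V,\mathbb F_3)$, and so acts by a scalar. For $y\in\Delta$, the commutator $[x,y]\in\Delta$ then acts trivially, so it lies in $V$ by (S). Since $V$ is arbitrary, $x$ centralizes $\Delta$. Apply (H). ∎

**Lemma 2.2.** *Let $U\le P$ be open. There are surface subgroups $V\lhd S_0$, with $S_0\lhd P$, such that $N_P(V)\le U$ and every prime factor of $[S_0:V]$ is at least $7$.*

*Proof.* By Lemma 2.1 and compactness of $P\setminus U$, there are surface subgroups $V_1,\dots,V_r$ with $\bigcap_i N_P(V_i)\le U$. Choose a surface subgroup $S_0\lhd P$ contained in all of them. Choose distinct primes $p_i>\max(5,[\Delta:S_0])$, and put
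$$W_i=H^1(S_0,\mathbb F_{p_i})^{V_i}.$$

The orders of torsion elements of $T$ divide $[\Delta:S_0]$. So, whenever $S_0\le V'\le\Delta$, the space
$$H^1(S_0,\mathbb F_{p_i})^{V'}\cong H^1(V',\mathbb F_{p_i})$$
has dimension $2g(V')$.

Let $V_i'$ be the pointwise stabilizer of $W_i$ in $\Delta$. It contains $V_i$ and has the same invariants, so $g(V_i')=g(V_i)\ge2$. The Riemann–Hurwitz formula forces $V_i'=V_i$. Thus every element of $P$ preserving $W_i$ normalizes $V_i$.

Let $V\le S_0$ be the intersection of the kernels of all elements of all the $W_i$. Since the primes are distinct, $S_0/V\cong\prod_iW_i^*$ and $W_i=\mathrm{Hom}(S_0/V,\mathbb F_{p_i})$. Hence $N_P(V)$ preserves every $W_i$, and so lies in $U$. ∎

**Lemma 2.3.** *Let $U\le P$ be open. There is a surface subgroup $S\lhd P$ such that, for all sufficiently large $m$, there is an open subgroup $R\lhd S$ with $S/R\cong \mathrm{Alt}(m)$ and $N_P(R)\le U$.*

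*Proof.* Take $V\lhd S_0$ from Lemma 2.2 and a surface subgroup $S\lhd P$ contained in $V$. Put $h=g(V)$. A surface group of genus $h$ surjects onto a free group of rank $h$, and $\mathrm{Alt}(m)$ is 2-generated. So there are at least $(m!/2)^{h-2}$ surjections $V\to \mathrm{Alt}(m)$.

Suppose $V<V'\le S_0$, and put $h'=g(V')\ge2$. Then $h-1\ge7(h'-1)$, which gives $2h'\le h-4$. Since $V'$ is topologically generated by $2h'$ elements, it has at most $(m!)^{h-4}$ homomorphisms to $\mathrm{Sym}(m)$.

The number of such $V'$ is finite and independent of $m$. So, for large $m$, some surjection $\psi:V\to \mathrm{Alt}(m)$ extends to no homomorphism $V'\to \mathrm{Sym}(m)$ with $V<V'\le S_0$.

We may assume $m\geq7$ and $m!/2>[V:S]$. Then $\psi(S)=\mathrm{Alt}(m)$ by simplicity. Put $R=S\cap\ker\psi$. The group $N_{S_0}(R)$ contains $V$. Its conjugation action on $S/R$ gives a homomorphism to $\mathrm{Aut}(\mathrm{Alt}(m))=\mathrm{Sym}(m)$ that extends $\psi$. Therefore $N_{S_0}(R)=V$. As $S_0\lhd P$, we conclude that $N_P(R)\le N_P(V)\le U$. ∎

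**Proposition 2.4.** *Let $U_0\le U$ be open subgroups of $P$. There is a surface subgroup $S\lhd P$, contained in $U_0$, with the following property. For all sufficiently large $m$ there is a finite $U$-set $\Xi$, partitioned into blocks of size $m$, such that:*

1. *$U$ permutes the blocks transitively, and the stabilizer of one block lies in $U_0$;*
2. *$S$ preserves each block and acts as the full product of the alternating groups of the blocks;*
3. *the kernel $J$ of the action of $S$ satisfies $N_P(J)=U$.*

*Proof.* Apply Lemma 2.3 to $U_0$, and put $U_1=N_P(R)$. Then $S\le U_1\le U_0$. The group $U_1$ acts on $\{1,\dots,m\}$ through $\mathrm{Aut}(S/R)=\mathrm{Sym}(m)$. Let
$$\Xi=U\times_{U_1}\{1,\dots,m\}$$
be the induced $U$-set. Its blocks are indexed by $U/U_1$, which gives (1).

On the block indexed by $uU_1$, the group $S$ acts as the alternating group, with kernel $uRu^{-1}$. These kernels are distinct and have nonabelian simple quotients. Therefore
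$$S/J\cong\prod_{uU_1\in U/U_1}S/uRu^{-1},$$
which gives (2).

It also follows that the groups $uRu^{-1}$ are exactly the maximal normal subgroups of $S$ containing $J$. So if $x\in P$ normalizes $J$, then $xRx^{-1}=uRu^{-1}$ for some $u\in U$, and $x\in uU_1\subset U$. Conversely, $U$ normalizes $J$. ∎

We apply this proposition twice: first to produce a given gerbe as a quotient, and then to fix the normalizer. The first step is a form of the Kaloujnine–Krasner embedding of an extension in a wreath product.

**Theorem 2.5.** *Let $U\le P$ be open, with image $H$ in $P/\Delta$. Let $E\to H$ be a surjection of profinite groups with finite kernel. Then there are an open subgroup $N\le U$ and a surjection $\varphi:N\to E$ over $H$ such that*
$$N_P(B)\le N\quad\text{whenever}\quad\ker\varphi\le B\le N.$$

*Proof.* **Step 1: a surjection onto $E$.** Let $G=\ker(E\to H)$. Choose an open normal subgroup $E_1\lhd E$ with $E_1\cap G=1$, and put $E_0=E/E_1$ and $Q=E/GE_1$. These groups are finite, and $E=E_0\times_QH$. Write $\bar u$ for the image of $u\in U$ in $Q$.

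Apply Proposition 2.4 with $U_0=\ker(U\to Q)$ and $m=t|G|$, where $t\ge2$ is large. By (1), there is a $U$-equivariant map $q$ from the set of blocks onto $Q$. Choose a function $\chi:\Xi\to E_0$ that, on each block $\beta$, takes each of the $|G|$ values above $q(\beta)$ exactly $t$ times.

Let $N_1$ be the set of $u\in U$ for which there is an $\varepsilon(u)\in E_0$ with
$$\chi(u\xi)=\varepsilon(u)\chi(\xi)\qquad\text{for all }\xi\in\Xi.$$
Then $N_1$ is an open subgroup, and $\varepsilon:N_1\to E_0$ is a homomorphism lifting $u\mapsto\bar u$. Together with $N_1\to H$, it defines a homomorphism $\varphi_1:N_1\to E$.

To see that $\varphi_1$ is onto, take $(e,h)\in E_0\times_QH$ and choose $u\in U$ above $h$. On each block $\beta$, both $\xi\mapsto\chi(u\xi)$ and $\xi\mapsto e\chi(\xi)$ take each value above $\bar u\,q(\beta)$ exactly $t$ times. They therefore differ by a permutation of $\beta$, which can be chosen even because $t\ge2$. By (2), there is an $s\in S$ with $\chi(us\xi)=e\chi(\xi)$ for all $\xi$. Since $S\le\Delta$, we get $\varphi_1(us)=(e,h)$.

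**Step 2: the normalizer.** Apply Proposition 2.4 to $\ker\varepsilon\le N_1$, and now let $S,\Xi,J$ denote the new data. Then $S\le\Delta\cap\ker\varepsilon=\ker\varphi_1$.

Choose a subset $\Theta\subset\Xi$ containing exactly one point of each block, and let $N$ be its stabilizer in $N_1$. The group $S$ acts transitively on such subsets, so $N_1=SN$. Hence $\varphi=\varphi_1|_N$ is onto.

Put $A=N\cap S$. By (2), the fixed set of $A$ in $\Xi$ is exactly $\Theta$, and the intersection of the $S$-conjugates of $A$ is $J$.

Suppose $\ker\varphi\le B\le N$. Then $B\cap S=A$. If $x\in P$ normalizes $B$, it normalizes $A$, and hence $J$, because $S\lhd P$. By (3), $x\in N_1$. It then preserves the fixed set $\Theta$ of $A$, so $x\in N$. ∎

## 3. The Galois action on curves

Hoshi and Mochizuki [HM, Theorem C] proved that, for every hyperbolic curve $C$ over a number field $k$, proper or not, the outer representation $\mathcal G_k\to\mathrm{Out}\,\pi_1^{\text{ét}}(C_{\overline{\mathbb Q}})$ is injective.

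**Lemma 3.1.** *Let $1\to\widehat T\to P\to\mathcal G_k\to1$ be an exact sequence of profinite groups, with $T$ a cocompact Fuchsian group and $k$ a number field. Suppose some open subgroup $P_1\le P$ is, compatibly with the map to $\mathcal G_k$, the étale fundamental group of a smooth projective geometrically connected curve of genus at least two over a finite extension of $k$. Then (H) holds.*

*Proof.* Let $Z$ be the centralizer of $\widehat T$. By (S), whose proof does not use (H), we have $Z\cap\widehat T=1$. By the Hoshi–Mochizuki theorem, $Z\cap P_1\subset\widehat T$, so $Z\cap P_1=1$. Thus $Z$ is finite and embeds as a normal subgroup of $\mathcal G_k$. The absolute Galois group of a number field has no nontrivial finite normal subgroup. ∎

**Proof of Theorem C.** Let $\mathcal E$ be the maximal extension of $\overline{\mathbb Q}(t)$ that is unramified outside $0,1,\infty$ and has ramification indices dividing $a,b,c$ there. It is Galois over $\mathbb Q(t)$. Its Galois group $P$ is an extension of $\mathcal G_{\mathbb Q}$ by $\widehat T$, where $T$ is the $(a,b,c)$ triangle group. Lemma 3.1 applies, taking for $P_1$ any open subgroup that meets $\widehat T$ in a surface subgroup.

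Let $U$ be the preimage of $\mathcal G_K$. Proposition 2.4, with $U_0=U$, gives surface subgroups $J$ of arbitrarily large index with $N_P(J)=U$. Each $J$ is normal in $\widehat T$, so it defines a regular dessin of type exactly $(a,b,c)$. The stabilizer of this dessin in $\mathcal G_{\mathbb Q}$ is $N_P(J)/\widehat T=\mathcal G_K$.

For type $(2,3,7)$, the underlying curve is a Hurwitz curve. The curve determines the dessin, since the covering is the quotient by the full automorphism group and the three branching orders are distinct. So the curve also has field of moduli $K$. ∎

## 4. Fibred ball quotients

For a number field $k$, let $\mathcal A_k(Y)\le\mathcal A(Y)$ be the subgroup fixing $k$ pointwise.

**Theorem 4.1.** *Let $X$ be a smooth projective geometrically connected variety over a number field $k$, with $X(k)\ne\emptyset$. Suppose that $X(\mathbb C)=\Lambda\backslash\mathbb B^n$ is a ball quotient with $n\ge2$, and that there is a surjective $k$-morphism $f:X\to C$ onto a smooth projective curve of genus at least two.*

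*Then there is a lattice $\Gamma\supset\Lambda$ with the following property. For every finite extension $K/k$ and every finite gerbe $E\to\mathcal G_K$, there are torsion-free subgroups $B\le\Gamma$ of arbitrarily large finite index whose ball quotients $X_B$ satisfy $\mathcal A_k(X_B)\cong E$ over $\mathcal G_k$.*

By Stein factorization, we may assume that $f$ has geometrically connected fibres.

### 4.1. The lattice attached to the fibration

Give $C(\mathbb C)$ the orbifold structure that records the multiplicities of the fibres of $f$. Its universal cover is $\mathbb D$. We use the standard homotopy sequence of a fibration [CKO; Py]: the map $f$ lifts to a holomorphic surjection $\tilde f:\mathbb B^n\to\mathbb D$, equivariant for a surjection $\Lambda\to\pi_1^{\rm orb}(C(\mathbb C))$ whose kernel is the image of the fundamental group of a smooth fibre.

Consequently, outside a closed discrete set $\Sigma\subset\mathbb D$, the map $\tilde f$ is a submersion with connected fibres. Define
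$$\Gamma=\{\gamma\in\mathrm{PU}(n,1): d(\tilde f\circ\gamma)\wedge d\tilde f=0\}.$$

**Lemma 4.2.** *The group $\Gamma$ is a cocompact lattice containing $\Lambda$. There is a surjection $\tau:\Gamma\to T$ onto a cocompact Fuchsian group such that $\tilde f\circ\gamma=\tau(\gamma)\circ\tilde f$. Its kernel $M$ is infinite.*

*Proof.* The group $\Gamma$ is the stabilizer of the foliation defined by $d\tilde f$. It is closed and contains $\Lambda$. By Borel density, its Lie algebra is an ideal in the simple Lie algebra of $\mathrm{PU}(n,1)$.

Now $\Gamma\neq\mathrm{PU}(n,1)$, because the stabilizer $\mathrm U(n)$ of a point preserves no cotangent line when $n\ge2$. So $\Gamma$ is discrete and contains $\Lambda$ with finite index.

For $\gamma\in\Gamma$, the function $\tilde f\circ\gamma$ is constant on the fibres of $\tilde f$ over $\mathbb D\setminus\Sigma$. It descends to a holomorphic map $\mathbb D\setminus\Sigma\to\mathbb D$. This extends to $\tau(\gamma):\mathbb D\to\mathbb D$, by removal of singularities and the maximum principle. Uniqueness shows that $\tau$ is a homomorphism to $\mathrm{Aut}(\mathbb D)$. Its image contains $\pi_1^{\rm orb}(C(\mathbb C))$ with finite index, so it is a cocompact Fuchsian group.

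If $M$ were finite, the torsion-free group $\Lambda$ would embed in $T$. This is impossible, since $\Lambda$ has cohomological dimension $2n>2$. ∎

### 4.2. Adding the Galois group

Let $\mathcal F$ be the union of the function fields of the connected finite étale covers of $X_{\overline{\mathbb Q}}$, viewed as a field of meromorphic functions on $\mathbb B^n$. Thus
$$\mathrm{Gal}(\mathcal F/\overline{\mathbb Q}(X))=\widehat\Lambda,\qquad \mathrm{Gal}(\mathcal F/k(X))=\pi_1^{\text{ét}}(X).$$

If $B\le\Lambda$ is normal of finite index in $\Gamma$, then $\Gamma/B$ acts faithfully on the corresponding cover. This action is defined over $\overline{\mathbb Q}$, because the cover has finite automorphism group. Hence $\gamma\cdot u=u\circ\gamma^{-1}$ extends to a faithful continuous action of $\widehat\Gamma$ on $\mathcal F$.

For every torsion-free finite-index subgroup $B\le\Gamma$, the fixed field $\mathcal F^B$ is the function field of a ball quotient $X_B$. The field $\mathcal F$ is also the union of the function fields of the connected finite étale covers of $X_B$.

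Let $\mathcal E$ be the algebraic closure of $k(C)$ in $\mathcal F$. In characteristic zero this means
$$\mathcal E=\{u\in\mathcal F:du\wedge d\tilde f=0\}.$$
Since the general fibre of $\tilde f$ is connected, $\mathcal E^B$ is the function field of the base of the fibration
$$f_B:X_B\to C_B,\qquad C_B(\mathbb C)=\tau(B)\backslash\mathbb D.$$
The groups $\tau(B)$ are cofinal among the finite-index subgroups of $T$. Therefore $\widehat\Gamma$ acts on $\mathcal E$ through a faithful action of $\widehat T$.

Define
$$\Pi=\{x\in\mathrm{Aut}(\mathcal F/k):x\mathcal E=\mathcal E\},$$
with the topology of pointwise convergence. It contains $\widehat\Gamma$ and $\pi_1^{\text{ét}}(X)$.

**Lemma 4.3.** *The group $\Pi$ is profinite, and the sequence $1\to\widehat\Gamma\to\Pi\to\mathcal G_k\to1$ is exact and has a continuous splitting $s$.*

*Proof.* A $k$-point of $X$ gives the splitting. Suppose $x\in\Pi$ fixes $\overline{\mathbb Q}$ pointwise. Choose finite-index subgroups $B,B'\le\Lambda$ with $x\mathcal F^\Lambda\subset\mathcal F^B$ and $x^{-1}\mathcal F^B\subset\mathcal F^{B'}$. These inclusions define dominant rational maps
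$$X_{B'}\dashrightarrow X_B\dashrightarrow X_\Lambda$$
whose composite is the natural covering.

Both maps are morphisms, since ball quotients contain no rational curves. The composite is étale and the first map is surjective, so the second is étale by the chain rule. It therefore lifts to some $\gamma\in\mathrm{PU}(n,1)$, and $xu=u\circ\gamma$ for all $u\in\mathcal F^\Lambda$.

Take $u\in\overline{\mathbb Q}(C)$ nonconstant. Since $xu\in\mathcal E$, we get $\gamma\in\Gamma$. Now $\gamma x$ fixes $\mathcal F^\Lambda$ pointwise, so $\gamma x\in\widehat\Lambda$ and $x\in\widehat\Gamma$. This proves exactness.

It follows that the open profinite subgroup $\pi_1^{\text{ét}}(X)$ has finite index in $\Pi$. So $\Pi$ is profinite. ∎

Let $\overline M$ be the kernel of the action of $\Pi$ on $\mathcal E$. It equals $\ker(\widehat\Gamma\to\widehat T)$. Thus it is the closure of $M$, and $\overline M\cap\Gamma=M$. Put $P=\Pi/\overline M$, so that
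$$1\to\widehat T\to P\to\mathcal G_k\to1.$$
The fixed field in $\mathcal E$ of a sufficiently small open subgroup of $P$ is a finite extension of $k(C)$. It is the function field of a curve uniformized by a torsion-free subgroup of $T$, and $\mathcal E$ is its maximal unramified extension. By Lemma 3.1, $P$ satisfies (H).

### 4.3. Torsion in the fibre direction

The next lemma plays the role of the congruence quotient in [LS].

**Lemma 4.4.** *There is an open subgroup $M_1$ of $\overline M$, normal in $\Pi$, such that $M_1\cap\Gamma$ is torsion-free and $\Phi=\overline M/M_1$ has trivial centre.*

*Proof.* Let $x\in M$ have prime order $\ell$. A finitely generated linear group in characteristic zero is virtually residually a finite $p$-group for all but finitely many primes $p$ (Platonov; see [We, Ch. 4]). Choose a prime $p\ne\ell$ and a normal finite-index subgroup $\Gamma'\le\Gamma$ that is residually a finite $p$-group.

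The subgroup $M\cap\Gamma'$ is infinite and normal in $\Gamma$, hence Zariski dense. So some $y\in M\cap\Gamma'$ does not commute with $x$. Choose a normal subgroup of $p$-power index in $\Gamma'$ that avoids $[x,y]$, and let $\Gamma''$ be the intersection of its $\Gamma$-conjugates. Then $\Gamma'/\Gamma''$ is a finite $p$-group.

Let $\Psi$ be the image of $M$ in $\Gamma/\Gamma''$. The image of $y$ lies in a normal $p$-subgroup of $\Psi$. Suppose the image of $x$ lay in the hypercentre $Z_\infty(\Psi)$. As the hypercentre is nilpotent and normal, the image of $x$ would lie in a normal $\ell$-subgroup of $\Psi$, and so would commute with the image of $y$. This contradicts the choice of $\Gamma''$. Thus $x$ survives in $\Psi/Z_\infty(\Psi)$, which is a finite continuous quotient of $\overline M$ with trivial centre.

The cocompact lattice $\Gamma$ has finitely many conjugacy classes of torsion elements. Choose such a quotient for one representative of each $\Gamma$-class of elements of prime order in $M$. Let $M_1$ be the intersection of all $\Pi$-conjugates of their kernels, with $M_1=\overline M$ if there are no such elements.

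An open subgroup of $\overline M$ has only finitely many $\Pi$-conjugates, so $M_1$ is open. The group $M_1\cap\Gamma$ has no element of prime order. Finally, $\Phi$ is a subdirect product of groups with trivial centre, so it has trivial centre. ∎

### 4.4. Symmetries of large covers preserve the fibration

Fix $M_1$ as in Lemma 4.4. The next proof uses the classical Hodge index bound for a variety with two fibrations.

**Lemma 4.5.** *There is a constant $c_0$ with the following property. Suppose $B\le\Gamma$ has finite index greater than $c_0$, that $\tau(B)$ is torsion-free, and that $B\cap M=M_1\cap\Gamma$. Then $B$ is torsion-free and*
$$\mathcal A_k(X_B)\cong N_\Pi(\widehat B)/\widehat B$$
*as profinite groups over $\mathcal G_k$.*

*Proof.* The kernel and the image of $\tau|_B$ are torsion-free, so $B$ is torsion-free. Let $\kappa$ be the canonical class of $X_B$. It is ample, and is represented by an invariant Kähler form $\omega$ on $\mathbb B^n$ that does not depend on $B$. In particular, $\kappa^n$ is a fixed positive multiple of $[\Gamma:B]$.

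Fix $z\in\mathbb D\setminus\Sigma$. Since $\tau(B)$ acts freely on $\mathbb D$, the fibre of $f_B$ over the image of $z$ is the smooth variety
$$F=(M_1\cap\Gamma)\backslash\tilde f^{-1}(z).$$
Hence $\delta=\kappa^{n-1}F=\int_F\omega^{n-1}$ is independent of $B$.

Let $x\in\mathcal A_k(X_B)$. It carries $f_B$ to a fibration whose base has function field $x\mathcal E^B$. Let $F'$ be a general fibre of this fibration. Semilinear automorphisms preserve the canonical class and intersection numbers, so $\kappa^{n-1}F'=\delta$.

Suppose $x\mathcal E^B\ne\mathcal E^B$. Both fields are algebraically closed in $\mathcal F^B$ and have transcendence degree one, so they are algebraically independent over $\overline{\mathbb Q}$. Thus $F'$ dominates $C_B$, and $\kappa^{n-2}FF'\ge1$. The classes $F^2$ and $F'^2$ are numerically zero. The Hodge index inequality therefore gives
$$4\delta^2=\big(\kappa^{n-1}(F+F')\big)^2\ge\kappa^n\cdot\big(\kappa^{n-2}(F+F')^2\big)\ge2\kappa^n.$$
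Choose $c_0$ so that $[\Gamma:B]>c_0$ implies $\kappa^n>2\delta^2$. Then every $x\in\mathcal A_k(X_B)$ preserves $\mathcal E^B$.

Every automorphism of the scheme $X_B$ lifts to its universal pro-étale cover, so $x$ extends to $\mathcal F$. The extension preserves $\mathcal E$, which is the algebraic closure of $\mathcal E^B$ in $\mathcal F$. It therefore lies in $\Pi$, and it normalizes $\widehat B=\mathrm{Gal}(\mathcal F/\mathcal F^B)$.

Thus restriction is a continuous surjection $N_\Pi(\widehat B)\to\mathcal A_k(X_B)$ with kernel $\widehat B$. ∎

### 4.5. Proof of Theorem 4.1

Let $E\to\mathcal G_K$ be a finite gerbe. For $u\in\Pi$, write $\bar u$ for its image in $P$.

Put $D=(W\cap\widehat\Gamma)M_1$, where $W$ is a sufficiently small open normal subgroup of $\Pi$. Then $D\lhd\Pi$ and $D\cap\overline M=M_1$. The image $\overline D$ of $D$ in $\widehat T$ is a surface subgroup, whose index we can make as large as we wish. We take it greater than $c_0$.

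Set
$$U=\overline M\,D\,s(\mathcal G_K),\qquad E'=U/D,$$
and let $a:U\to E'$ be the quotient map. The subgroup $U$ is open in $\Pi$. The map $E'\to\mathcal G_K$ is a finite gerbe with kernel $a(\overline M)\cong\Phi$.

Apply Theorem 2.5 to $U/\overline M\le P$ and the finite gerbe $E\times_{\mathcal G_K}E'$. We obtain an open subgroup $\overline N\le U/\overline M$ and a surjection
$$(\varphi,\varphi'):\overline N\longrightarrow E\times_{\mathcal G_K}E'$$
over $\mathcal G_K$. They satisfy
$$N_P(\ker\varphi)=\overline N,\qquad \varphi'(\ker\varphi)=\Phi.\tag{1}$$
The first equality holds because $\ker\varphi$ is normal in $\overline N$ and contains $\ker(\varphi,\varphi')$. The second follows from surjectivity.

Define the graph subgroup
$$N=\{u\in U:\bar u\in\overline N\text{ and }a(u)=\varphi'(\bar u)\}.$$
It satisfies $N\cap\overline M=M_1$.

It also maps onto $\overline N$. Indeed, if $u\in U$ and $\bar u\in\overline N$, then $a(u)$ and $\varphi'(\bar u)$ have the same image in $\mathcal G_K$. They differ by an element of $a(\overline M)$, so some element of $u\overline M$ lies in $N$. In particular, the closed subgroup $N$ has finite index and is open.

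The map $u\mapsto\varphi(\bar u)$ is a surjection $N\to E$ over $\mathcal G_K$. Its kernel is open in $\widehat\Gamma$, so it equals $\widehat B$ for a finite-index subgroup $B\le\Gamma$. The image of $\widehat B$ in $P$ is $\ker\varphi\le\overline D$. Moreover,
$$\widehat B\cap\overline M=M_1,\qquad a(\widehat B)=\Phi,$$
the latter by (1).

We claim that $N_\Pi(\widehat B)=N$. The subgroup $N$ normalizes $\widehat B$. Conversely, let $x$ normalize $\widehat B$. By (1), $\bar x\in\overline N$. After multiplying $x$ by an element of $N$, we may assume $x\in\overline M$. Then for every $b\in\widehat B$,
$$[x,b]\in\widehat B\cap\overline M=M_1\le D.$$
Thus $a(x)\in\Phi$ centralizes $a(\widehat B)=\Phi$. Since $\Phi$ has trivial centre, $x\in D\cap\overline M=M_1\le N$. This proves the claim.

Finally, $\tau(B)\le\overline D\cap T$ is torsion-free, $B\cap M=M_1\cap\Gamma$, and $[\Gamma:B]\ge[\widehat T:\overline D]>c_0$. By Lemma 4.5, $B$ is torsion-free and
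$$\mathcal A_k(X_B)\cong N/\widehat B\cong E.$$
Shrinking $W$ makes $[\Gamma:B]$ arbitrarily large. ∎

## 5. Examples over $\mathbb Q$ and proof of Theorem A

We use the following case of the theorem of Deligne and Mostow [DM, §§10–11]. Let $\mu_1,\dots,\mu_{n+3}$ be positive rational numbers with sum $2$, no subset of which has sum $1$. Suppose every $k_{ij}=(1-\mu_i-\mu_j)^{-1}$, for $i<j$, is a positive integer.

Let $Q_\mu$ be the moduli space of $n+3$ labelled points of $\mathbb P^1$ in which every set of coinciding points has total weight less than $1$. It is smooth and projective over $\mathbb Q$. The complement of $M_{0,n+3}$ in $Q_\mu$ is the union of the divisors $D_{ij}=\{x_i=x_j\}$.

Then $Q_\mu(\mathbb C)\cong\Gamma_\mu\backslash\mathbb B^n$ for a cocompact lattice $\Gamma_\mu$. The quotient map is unramified over $M_{0,n+3}$ and has ramification index $k_{ij}$ along $D_{ij}$. Since the ball is simply connected, $\Gamma_\mu$ is the quotient of $\pi_1(M_{0,n+3}(\mathbb C))$ by the normal closure of the $k_{ij}$-th powers of the meridians of the $D_{ij}$.

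The fibrations below come from forgetting points, as in [De].

**Proposition 5.1.** *For $n=2$ and $n=3$, some variety $X$ satisfies the hypotheses of Theorem 4.1 with $k=\mathbb Q$.*

*Proof.* Take
$$\mu=\tfrac15(2,2,2,2,2),\ r=5\quad(n=2),\qquad\quad \mu=\tfrac18(3,3,3,3,3,1),\ r=4\quad(n=3).$$
In the first case every $k_{ij}$ equals $5$. In the second, $k_{ij}=4$ for $i<j\le5$, and $k_{i6}=2$. In neither case does a subset of the weights have sum $1$.

Let $\mathcal F_\mu$ be the maximal extension of $\overline{\mathbb Q}(Q_\mu)$ that is étale over $M_{0,n+3}$ and has ramification indices dividing $k_{ij}$ along $D_{ij}$. Its Galois group is $\widehat\Gamma_\mu$. It is Galois over $\mathbb Q(Q_\mu)$, because the $D_{ij}$ are defined over $\mathbb Q$. Call this larger Galois group $\Pi_\mu$. A decomposition group above a rational point of $M_{0,n+3}$ gives a section $s:\mathcal G_{\mathbb Q}\to\Pi_\mu$.

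Let $t$ be the cross-ratio of $x_1,\dots,x_4$. The zeros and poles of $t$ and $1-t$ lie on the divisors $D_{ij}$ with $i<j\le4$, where $k_{ij}=r$. Therefore $t^{1/r}$ and $(1-t)^{1/r}$ belong to $\mathcal F_\mu$.

Choose a torsion-free finite-index subgroup $\Lambda\le\Gamma_\mu$ such that $\widehat\Lambda$ is normal in $\Pi_\mu$ and fixes these two elements. Let $X$ be the normalization of $Q_\mu$ in the fixed field of $\widehat\Lambda\,s(\mathcal G_{\mathbb Q})$. Then $X$ is projective and geometrically connected, and it has a rational point by the choice of $s$. Its analytification is $\Lambda\backslash\mathbb B^n$, so it is smooth.

Let $C$ be the smooth projective curve whose function field is the algebraic closure of $\mathbb Q(t)$ in $\mathbb Q(X)$. In characteristic zero, $\overline{\mathbb Q}(C)$ remains algebraically closed in $\overline{\mathbb Q}(X)$. It therefore contains $t^{1/r}$ and $(1-t)^{1/r}$. So $C_{\overline{\mathbb Q}}$ dominates the Fermat curve of degree $r$, and has genus at least three. The dominant rational map $X\dashrightarrow C$ is then a surjective morphism. ∎

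**Proof of Theorem A.** The first assertion follows from Theorem 4.1 and Proposition 5.1. The examples have unbounded volume, so they form infinitely many isomorphism classes.

For the second, write $d=n_0+\dots+n_r$ with each $n_i\in\{2,3\}$. Choose ball quotients $Y_i$ of dimension $n_i$ with $\mathcal A(Y_0)\cong E$ and $\mathcal A(Y_i)\cong\mathcal G_{\mathbb Q}$ for $i\ge1$. We can arrange that the top self-intersections of their canonical classes are pairwise distinct.

The product $Z=\prod_iY_i$ has ample canonical bundle. It is rigid by the Künneth formula, because $H^0(T_{Y_i})=H^1(T_{Y_i})=0$.

Galois conjugates of ball quotients are ball quotients, by Yau's characterization in terms of Chern numbers. An isomorphism $Z^\sigma\to Z$ therefore lifts to an automorphism of a product of balls. By H. Cartan's theorem, such an automorphism is a product of isomorphisms between the factors, up to a permutation. The distinct canonical self-intersections force the permutation to be trivial.

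So isomorphisms $Z^\sigma\to Z$ are exactly products of isomorphisms $Y_i^\sigma\to Y_i$. For each $i\ge1$ and each $\sigma$ there is exactly one of these. Hence $\mathcal A(Z)\cong\mathcal A(Y_0)\cong E$. Varying $Y_0$ gives infinitely many examples. ∎

**Proof of Corollary B.**

1. Take $E=\mathcal G_K$.

2. Choose $m$ with $m\alpha=0$, and take the extension of $\mathcal G_K$ by the $m$-th roots of unity with class $\alpha\in\mathrm{Br}(K)[m]=H^2(\mathcal G_K,\mu_m)$. It splits over $\mathcal G_L$ exactly when $L$ splits $\alpha$.

3. Take $K=\mathbb Q(i)$ and $E=G\times\mathcal G_K$. Then $\mathrm{Aut}(Y)\cong G$, and $Y$ is not isomorphic to its complex conjugate. Every isometry of a ball quotient is holomorphic or antiholomorphic, so $G$ is the full isometry group.

4. Choose $K$ on which $\sigma$ agrees with neither the identity nor complex conjugation, and take $Y$ with field of moduli $K$. Then $Y^\sigma$ is isomorphic to neither $Y$ nor its complex conjugate. By Mostow rigidity, the fundamental groups are not isomorphic. ∎

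In dimensions $d\ge4$ our rigid examples are products. Theorem 4.1 would give ball quotients in any dimension where its fibration hypothesis can be met over $\mathbb Q$. We do not know such an example for $d\ge4$.
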